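\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\id}{\mathbf{1}}

\begin{document}

\title[Mean conservation without positive correlations]{Mean conservation of nodal connectivity and volume for Gaussian fields without positive correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beliaev, Muirhead and Wigman showed that the mean connectivity and volume of the nodal domains of a stationary Gaussian field on $\R^d$ are conserved exactly when these domains do not percolate, and predicted that this happens if and only if $d=2$. We prove the prediction under a spectral condition that does not restrict the sign of the covariance, assuming isotropy when $d\ge3$. In particular, the planar band-limited field with full band does not percolate, whereas the monochromatic random wave percolates in every dimension $d\ge4$. The main tool is a pair of inequalities that replace positive association and independence at the cost of a constant in the exponent.
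\end{abstract}

\maketitle

\section{Introduction}

\subsection{The connectivity and volume measures}
Let $F:\R^d\to\R$, $d\ge2$, be a centred stationary Gaussian field with spectral measure $\rho$. Its \emph{nodal domains} are the components of $\{F\neq0\}$. The usual axioms on $\rho$ are:
\begin{enumerate}
\item[$(\rho1)$] $\rho$ has no atoms;
\item[$(\rho2)$] $\int|\lambda|^p\,d\rho(\lambda)<\infty$ for some $p>6$;
\item[$(\rho3)$] $\rho$ is not supported in a hyperplane;
\item[$(\rho4)$] the Nazarov--Sodin constant $c_{NS}(\rho)$, the asymptotic number of nodal domains per unit volume \cite{NS}, is positive.
\end{enumerate}
Consider the graph whose vertices are the nodal domains contained in a ball of radius $R$, two domains being adjacent if they share a boundary component. As $R\to\infty$, the empirical distribution of its degrees tends to a deterministic probability measure $\mu_{\Gamma(F)}$ \cite{SW}. The empirical distribution of the volumes also has a limit, with distribution function $\Psi_F$ \cite{BW}.

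Since the nodal domains form a tree and fill the space, one would expect these limits to have means $2$ and $1/c_{NS}(\rho)$. Whether they do depends on the probability $\Pc$ that the origin lies in an unbounded nodal domain.

\begin{theorem}[{\cite[Theorems 1.3 and 1.5(a)]{BMW}}]\label{thm:BMW}
Under $(\rho1)$--$(\rho4)$ one has $\sum_k k\,\mu_{\Gamma(F)}(k)\le2$, with equality if and only if $\Pc=0$. Moreover $\int_0^\infty(1-\Psi_F(t))\,dt=(1-\Pc)/c_{NS}(\rho)$.
\end{theorem}

\subsection{Percolation of nodal domains}
It was predicted in \cite{BMW} that, for generic fields, $\Pc=0$ if and only if $d=2$. Most progress has required a non-negative covariance, which is equivalent to the FKG inequality \cite{Pi}.

For $d=2$ and non-negative covariance, the absence of percolation goes back to Alexander \cite{Al}, and box-crossing estimates were obtained in \cite{BG1,MV,KT}. Without the sign condition, Muirhead, Rivera and Vanneuville \cite{MRV} proved that the critical level is zero, and left the behaviour at level zero as a conjecture. The results at that level known to us concern additive fields \cite{Mu} and small perturbations of FKG lattice models \cite{BG2}.

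For $d\ge3$, Duminil-Copin, Rivera, Rodriguez and Vanneuville \cite{DRRV} proved percolation in thick slabs for isotropic fields with non-negative and rapidly decaying covariance. Rivera \cite{Ri} deduced percolation for the monochromatic random wave in sufficiently high dimension. Sarnak has conjectured that it holds for all $d\ge3$; see \cite{DRRV}.

\subsection{Mean (non-)conservation}
Let $\pi:\R^d\to\R^2$ be the projection onto the first two coordinates, so that $\pi_*\rho$ is the spectral measure of the restriction of $F$ to a plane.

\begin{definition}[The axiom $(\rho5)$]
We say that $\rho$ satisfies $(\rho5)$ if the measure $(1+|\lambda|)^{10}d\rho(\lambda)$ is finite, its image under $\pi$ has a bounded density, and the density of $\pi_*\rho$ is bounded away from zero near the origin.
\end{definition}

Our principal result decides the alternative in Theorem \ref{thm:BMW}.

\begin{theorem}\label{thm:main}
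Let $F$ satisfy $(\rho1)$--$(\rho5)$, and if $d\ge3$ suppose that $F$ is isotropic. Then the equalities
\[
\sum_{k=0}^\infty k\,\mu_{\Gamma(F)}(k)=2,\qquad \int_0^\infty(1-\Psi_F(t))\,dt=\frac1{c_{NS}(\rho)}
\]
both hold if $d=2$. If $d\ge3$, both left-hand sides are strictly smaller than the corresponding right-hand sides.
\end{theorem}

It follows from Theorem \ref{thm:BMW} and the next statement.

\begin{theorem}\label{thm:perc}
Let $F$ satisfy $(\rho5)$.
\begin{enumerate}[(a)]
\item If $d=2$, then a.s.\ every nodal domain of $F$ is bounded.
\item Let $d\ge3$ and let $F$ be isotropic. For every $\varepsilon>0$ there is $u>0$ such that a.s.\ $\{F>u\}$ has an unbounded component in the slab $\R^2\times[-\varepsilon,\varepsilon]\times\{0\}^{d-3}$. Consequently $\Pc>0$, and for each $|\ell|<u$ the set $\{F=\ell\}\cap(\R^3\times\{0\}^{d-3})$ a.s.\ has an unbounded component.
\end{enumerate}
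\end{theorem}

No symmetry is assumed in (a), and the slab in (b) may be arbitrarily thin.

\subsection{Correlation inequalities}
Call a centred stationary planar Gaussian field \emph{$\kappa$-regular} if its spectral measure has a density $w$ with
\[
\kappa^{-1}\id_{|\xi|\le1/\kappa}\le w(\xi)\le\kappa(1+|\xi|)^{-8}.
\]
Such a field is a.s.\ $C^2$. A planar field satisfying $(\rho5)$ is $\kappa$-regular for some $\kappa$.

\begin{theorem}\label{thm:corr}
Let $f,g$ be independent $\kappa$-regular fields, let $\delta\in[0,1]$, and set $G=f+\delta|g|$. Let $A_1,\dots,A_n$ be Borel events of $G$, either all increasing or all decreasing. There is $C\ge1$, depending only on $\kappa$, such that:
\begin{enumerate}[(a)]
\item $\PP(\bigcap_iA_i)\ge\prod_i\PP(A_i)^{C}$;
\item if each $A_i$ depends only on $G|_{D_i}$, and the sets $D_i$ are at mutual distance at least $2$, then $\PP(\bigcap_iA_i)\le\prod_i\PP(A_i)^{1/C}$.
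\end{enumerate}
\end{theorem}

The case $\delta=0$ suffices for the planar results.

\section{Outline of the paper}

\subsection{Applications}

\subsubsection{Fields with integrable covariance}
Axiom $(\rho5)$ holds if the covariance $r_F$ and its derivatives up to order $d+11$ are integrable and $\int r_F\ne0$. The covariance may take negative values of any size compatible with this.

\subsubsection{Band-limited functions}
For $\alpha\in[0,1]$ let $F_{d,\alpha}$ have the uniform spectral measure on $\{\alpha\le|\lambda|\le1\}$. These fields are the local limits of the band-limited ensembles of \cite{SW}, and they satisfy $(\rho1)$--$(\rho4)$. The case $\alpha=1$ is the monochromatic random wave, for which $\pi_*\rho$ has density proportional to $(1-|\xi|^2)_+^{(d-4)/2}$ when $d\ge3$. Thus $(\rho5)$ holds in the cases
\[
d=2,\ \alpha=0;\qquad d=3,\ 0\le\alpha<1;\qquad d\ge4,\ 0\le\alpha\le1.
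\]
In all of them we confirm the conjecture of \cite[\S2.1.3]{BMW} on the positivity of $\Pc$. In particular the mean connectivity of $F_{2,0}$ is exactly $2$, and Sarnak's conjecture holds for all $d\ge4$.

\subsubsection{Cases not covered}
We do not settle the cases $d=2$, $\alpha>0$ and $d=3$, $\alpha=1$. For $F_{2,1}$ even Theorem \ref{thm:corr}(a) is false. Indeed the average of $F_{2,1}$ over $\{|x|=r\}$ equals $J_0(r)F_{2,1}(0)$, so if $J_0(r)<0$, the increasing events that this average is positive and that $F_{2,1}(0)>0$ are disjoint.

Some hypothesis beyond $(\rho1)$--$(\rho4)$ is necessary in the plane. Let $Y_0,Y_1,Y_2$ be independent processes on $\R$ with covariance $e^{-t^2}/2$, and let
\[
F(x_1,x_2)=Y_0(x_1)+Y_1(x_1)\cos x_2+Y_2(x_1)\sin x_2 .
\]
Then $(\rho1)$--$(\rho3)$ hold. With positive probability $F$ is within $1/4$ of $\cos x_2-x_1^2-1/2$ on $[-1,1]\times[-\pi,\pi]$, and so has a bounded nodal domain; this gives $(\rho4)$. However, $F>0$ on the whole line $\{x_1=0\}$ with positive probability, so $\Pc>0$.

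\subsection{Outline of the proofs of the main results}
Write $S_s=[-s,s]^2$, and call $Q_j=j+[0,1]^2$, $j\in\Z^2$, a \emph{cell}. A set \emph{crosses} a rectangle if it contains a path in the rectangle joining its two shorter sides. A field is \emph{square-symmetric} if its law is invariant under the symmetries of $S_1$. Constants $c,C>0$ may change from line to line. They depend only on $\kappa$ in Sections \ref{s:corr} and \ref{s:plane}, and only on $F$ in Section \ref{s:high}.

\smallskip\noindent\textbf{Step 1.} We prove Theorem \ref{thm:corr} in Section \ref{s:corr}. A variational formula expresses $-\log\PP(A)$ as the least cost of an adapted drift that steers the field into $A$. Every drift has a non-negative majorant of comparable cost, and this allows drifts for different monotone events to be merged or separated. The use of this formula to prove Gaussian inequalities is due to Borell \cite{Bor}, and part (b) is a relative of the Brascamp--Lieb type inequalities in \cite{Le,CDP}.

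\smallskip\noindent\textbf{Step 2.} In Section \ref{s:plane} we deduce Theorem \ref{thm:perc}(a) and two quantitative statements.

\begin{proposition}\label{p:rsw}
Let $f$ be $\kappa$-regular and square-symmetric. For $m\ge1$ and $R\ge2$, the set $\{f>0\}$ crosses $[0,mR]\times[0,R]$ with probability at least $c(\kappa,m)>0$. Moreover, for $1\le r\le R$,
\begin{equation}\label{e:arm}
\PP\big(\{f>0\}\text{ connects }S_r\text{ to }\partial S_R\big)\le C(r/R)^c .
\end{equation}
\end{proposition}

\begin{proposition}\label{p:window}
Let $v$ be $\kappa$-regular and square-symmetric, and suppose that its spectral density satisfies
\begin{equation}\label{e:mod}
\|w(\cdot+a)-w\|_{L^1}\le\kappa|a|^{1/2},\qquad a\in\R^2 .
\end{equation}
There is $\theta=\theta(\kappa)\in(0,1)$ such that $\{v>-R^{-\theta}\}$ crosses $[-4R,4R]\times[-R/2,R/2]$ with probability tending to $1$ as $R\to\infty$, uniformly over such $v$.
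\end{proposition}

\smallskip\noindent\textbf{Step 3.} For Theorem \ref{thm:perc}(b) we may take $d=3$, since restriction to $\R^3$ preserves isotropy and $(\rho5)$. Write points as $(x,z)\in\R^2\times\R$, and set
\begin{equation}\label{e:fg}
f=F(\cdot,0),\qquad g=\partial_zF(\cdot,0),\qquad G=f+\delta|g| .
\end{equation}
On a surface that moves up or down by $\delta$ according to the sign of $g$, the field $F$ equals $G$ up to errors of order $\delta^2$. In Section \ref{s:high} we show that the gain from the term $\delta|g|$ exceeds these errors.

\begin{proposition}\label{p:gain}
Let $F$ be an isotropic field on $\R^3$ satisfying $(\rho5)$. There is $K\ge2$ such that, with $R=\delta^{-K}$, the set $\{G>\delta^{3/2}\}$ crosses $[-3R,3R]\times[-R,R]$ with probability tending to $1$ as $\delta\to0$.
\end{proposition}

This is an enhancement result in the spirit of \cite{AG}, but it is proved by a coupling. A Peierls argument based on Theorem \ref{thm:corr}(b) then completes the proof.

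\section{Proof of the correlation inequalities}\label{s:corr}

We use the formula of Bou\'e--Dupuis \cite{BoD}, in the infinite-dimensional form of \cite[Theorem 3.6]{BuD}. Let $(B_t)$ be a Brownian motion in a separable Hilbert space $E$, and let $H$ be the Cameron--Martin space of $B_1$. For bounded Borel $\varphi:E\to\R$,
\begin{equation}\label{e:BD}
\Lambda(\varphi):=-\log\E e^{-\varphi(B_1)}=\inf_u\E\Big[\varphi\Big(B_1+\int_0^1u_t\,dt\Big)+\frac12\int_0^1\|u_t\|_H^2\,dt\Big],
\end{equation}
where $u$ ranges over predictable square-integrable $H$-valued processes.

We also need the following lemma. The function $\psi$ in it is the one used in \cite{Se}.

\begin{lemma}\label{l:maj}
Let $f$ be $\kappa$-regular, with Cameron--Martin space $H_f$.
\begin{enumerate}[(i)]
\item For all $h\in H_f$, $\ \sum_j\sup_{Q_j}|h|^2\le C\|h\|^2_{H_f}$.
\item There is $\psi\ge0$, with $\psi\ge1$ on $Q_0$, such that $\|\sum_ja_j\psi(\cdot-j)\|^2_{H_f}\le C\sum_ja_j^2$ for all $a\in\ell^2(\Z^2)$.
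\item $\PP(f>0\text{ on }S_3)\ge c$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:corr} assuming Lemma \ref{l:maj}]
Regard $\omega=(f,g)$ as a Gaussian vector in the Hilbert space of pairs of functions whose derivatives up to order two lie in $L^2(e^{-|x|}dx)$. This space embeds in the pairs of continuous functions. Let $E$ be the closure in it of $H=H_f\oplus H_g$, and take $B_1$ with the law of $\omega$. For $h=(h',h'')\in H$ and $a\in\ell^2(\Z^2)$ put
\[
m_j(h)=\sup_{Q_j}(|h'|+|h''|),\qquad \Theta a=\Big(\sum_ja_j\psi(\cdot-j),\,0\Big).
\]
By Lemma \ref{l:maj}, $\sum_jm_j(h)^2\le C\|h\|_H^2$ and $\|\Theta a\|_H^2\le C\sum_ja_j^2$. If $a\ge0$, and $a_j\ge m_j(h)$ whenever $Q_j$ meets a set $D$, then
\begin{equation}\label{e:dom}
G(\omega-\Theta a)\le G(\omega+h)\le G(\omega+\Theta a)\quad\text{on }D .
\end{equation}
Since $m_j(\int u_t\,dt)\le\int m_j(u_t)\,dt$, we may apply \eqref{e:dom} to time integrals of drifts.

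Suppose that the $A_i$ are increasing; for decreasing events replace $\Theta$ by $-\Theta$. Fix $N>0$ and let $\varphi_i=N\id_{A_i^c}\ge0$.

(a) Given drifts $u^1,\dots,u^n$, define $a_{t,j}=\max_im_j(u^i_t)$ and $u_t=\Theta a_t$. This drift is predictable, and $\|u_t\|_H^2\le C\sum_i\|u^i_t\|_H^2$. By \eqref{e:dom},
\[
\varphi_i\Big(B_1+\int u_t\,dt\Big)\le\varphi_i\Big(B_1+\int u^i_t\,dt\Big)\quad\text{for every }i.
\]
Insert $u$ in \eqref{e:BD} for $\sum_i\varphi_i$ and take the infimum over the $u^i$. As $\varphi_i\ge0$, this gives $\Lambda(\sum_i\varphi_i)\le C\sum_i\Lambda(\varphi_i)$.

(b) Given a drift $u$, define $a^i_{t,j}=m_j(u_t)\id\{Q_j\cap D_i\ne\emptyset\}$ and $u^i_t=\Theta a^i_t$. No cell meets two of the $D_i$, so $\sum_i\|u^i_t\|_H^2\le C\|u_t\|_H^2$. By \eqref{e:dom} on $D_i$,
\[
\varphi_i\Big(B_1+\int u^i_t\,dt\Big)\le\varphi_i\Big(B_1+\int u_t\,dt\Big).
\]
Hence $\sum_i\Lambda(\varphi_i)\le C\Lambda(\sum_i\varphi_i)$.

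As $N\to\infty$, we have $\Lambda(\varphi_i)\to-\log\PP(A_i)$ and $\Lambda(\sum_i\varphi_i)\to-\log\PP(\bigcap_iA_i)$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:maj}]
Up to a normalising constant, $\|h\|_{H_f}^2=\int|\hat h|^2/w$. The upper bound on $w$ gives $\|h\|_{W^{2,2}(\R^2)}\le C\|h\|_{H_f}$, and (i) follows from the Sobolev embedding on each cell.

For (ii), let $\psi$ be a large multiple of $|\hat\beta|^2$, where $\beta\ge0$ is a smooth bump supported in a sufficiently small disc about the origin. Then $\psi\ge1$ on $Q_0$, and $\hat\psi$ is supported in $\{|\xi|\le1/\kappa\}$. For functions with this spectrum the $H_f$-norm is at most $C$ times the $L^2$-norm. Since $\psi$ is Schwartz, $\|\sum_ja_j\psi(\cdot-j)\|_2^2\le C\sum_ja_j^2$.

For (iii), note that $\E\sup_{S_3}|f|\le C$. By (ii) there is $h$ with $\|h\|_{H_f}\le C$ such that $f+h>0$ on $S_3$ with probability at least $1/2$. Now use the Cameron--Martin bound $\PP(f+h\in A)^2\le e^{\|h\|^2}\PP(f\in A)$.
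\end{proof}

\section{Analysis of planar crossings}\label{s:plane}

By Bulinskaya's lemma \cite[Chapter 6]{AW}, zero is a.s.\ a regular value of a $\kappa$-regular field and of its restriction to any given line or circle. In particular, its unbounded nodal domains contain paths tending to infinity, and for a square-symmetric field $\{f>0\}$ joins the left and right sides of a square with probability $1/2$.

\subsection{Proof of Theorem \ref{thm:perc}(a)}
We follow Zhang's non-coexistence argument, choosing arcs as in Glazman--Harel--Zelesko \cite{GHZ}. We need Severo's uniqueness theorem \cite[Theorem 1.1]{Se}. It states that $\{F\ge0\}$ a.s.\ has at most one unbounded component, provided that $F$ is ergodic, its covariance is $C^8$, the vector $(F(0),\nabla F(0))$ is non-degenerate, and the spectral density is bounded below near the origin. All of this follows from $(\rho5)$. As zero is a regular value, each of $\{F>0\}$ and $\{F<0\}$ has at most one unbounded component.

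Suppose that $\Pc>0$. By symmetry and ergodicity, $\{F>0\}$ a.s.\ has an unbounded component. For a closed arc $I$ of the circle $\Gamma_r=\{|x|=r\}$, let $E(I)$ be the increasing event that $I$ is joined to every larger circle by a path in $\{F>0\}\cap\{|x|\ge r\}$. Put $L(I)=-\log\PP(E(I)^c)$. Then:
\begin{itemize}
\item $L(\Gamma_r)\to\infty$ as $r\to\infty$;
\item $L(I)\le C_1$ if $I$ has length at most $1$, by Lemma \ref{l:maj}(iii) applied to $-F$;
\item $L(\bigcup_iI_i)\le C\sum_iL(I_i)$, by Theorem \ref{thm:corr}(a) for the events $E(I_i)^c$.
\end{itemize}
Divide $\Gamma_r$ into arcs of length at most $1$. Go round the circle merging consecutive arcs, and start a new group each time the value of $L$ on the current group reaches $3$. Every group, complete or not, has $L\le C(3+C_1)$. If fewer than four groups were completed, we would have $L(\Gamma_r)\le4C^2(3+C_1)$, which is false for large $r$.

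So there are four consecutive arcs with $\PP(E(I))\ge1-e^{-3}$, and the same bound holds for $-F$. With probability at least $1-4e^{-3}>0$, four paths of alternating signs lead from these arcs to infinity outside the disc. If the two positive paths lie in one nodal domain, that domain separates the two negative paths. Hence one of the two signs has two unbounded components, a contradiction. \qed

\subsection{Proof of Proposition \ref{p:rsw}}
The geometric scheme is that of Tassion \cite{Ta}, with Theorem \ref{thm:corr} in place of FKG and quasi-independence. All paths and circuits lie in $\{f>0\}$ unless stated otherwise. We use the following fact.
\begin{itemize}
\item[$(*)$] In a vertical strip, a path joining two points of one side meets every path that joins a point between them to the opposite side.
\end{itemize}
Let $p(s)$ be the probability of crossing $[-4s/3,4s/3]\times[-s,s]$, and let $\mathcal A_s$ be the closed annulus between $\partial S_s$ and $\partial S_{3s}$. Crossings of translates of this rectangle that overlap in squares are linked by vertical crossings of those squares. So, by Theorem \ref{thm:corr}(a), a lower bound on $p(s)$ gives lower bounds, independent of $s$, for crossing any $ms\times2s$ rectangle and for a circuit in $\mathcal A_s$.

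Let $H_s(I)$ be the event that a path in $S_s$ joins the left side to $\{s\}\times I$. By reflection, $\PP(H_s([0,s]))\ge1/4$. Define
\[
\alpha(s)=\sup\{a\in[0,s/2]:\PP(H_s([a,s]))\ge1/8\}.
\]
If $\alpha(s)<s/2$ and $\alpha(s)<a\le s$, then
\begin{equation}\label{e:narrow}
\PP\big(H_s([0,a])\setminus H_s([a,s])\big)\ge1/8 .
\end{equation}
Let $X_s(a)$ be the event that one component of $\{f>0\}\cap S_s$ meets all four segments $\{\pm s\}\times[a,s]$ and $\{\pm s\}\times[-s,-a]$. It is implied by four reflected copies of $H_s([a,s])$ together with a vertical crossing of $S_s$. Therefore
\begin{equation}\label{e:X}
\PP(X_s(a))\ge c\qquad\text{for }0<a<\alpha(s).
\end{equation}
Call a scale $s=(3/2)^n$, $n\ge0$, \emph{good} if $s=1$, or $\alpha(s)=s/2$, or $\alpha(s)<2\alpha(2s/3)$.

\smallskip\noindent\emph{Claim 1: $p(s)\ge c$ at every good scale.} For $s=1$ this is Lemma \ref{l:maj}(iii).

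If $\alpha(s)=s/2$, take the translates of $X_s(s/4)$ by $(0,is/4)$, $0\le i\le12$. Consecutive components meet. Indeed, suppose that the first touches the left side at heights $a\le-s/4$ and $b\ge s/4$, and the second at heights $a'\le0$ and $b'\ge s/2$. Then $a'\in[a,b]$ or $a\in[a',b']$, and $(*)$ applies. The union of the components crosses $[-s,s]\times[0,8s/3]$, and we conclude by \eqref{e:X} and Theorem \ref{thm:corr}(a).

In the remaining case put $s'=2s/3$ and choose $a$ with $\alpha(s)/2<a<\alpha(s')\le s/3$. By \eqref{e:narrow}, with probability at least $1/8$ a path in $S_s-(s/3,a)$ joins the left side of this square to $\{s'\}\times[-a,a]$. By $(*)$, this path meets the component given by $X_{s'}(a)$. So does a path given by the mirror image of this event. Together the three cross $[-4s/3,4s/3]\times[-s-a,s-a]$, and Theorem \ref{thm:corr}(a) applies again.

\smallskip\noindent\emph{Claim 2: consecutive good scales have bounded ratio.} Let $s$ be good, and suppose that $t_i=(3/2)^is$ is not good for $1\le i\le n$. Then
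\[
\alpha(t_i)\le2^{i-n}\alpha(t_n)\le2^i(3/4)^ns .
\]
Given $N$, if $n$ is large enough in terms of $N$, it follows that $\alpha(t_i)<s$ for $1\le i\le N$.

Let $t=t_i$ with $3\le i\le N$, so that $t\ge3s$. By \eqref{e:narrow}, each of the squares $S_t\pm(t,0)$ contains, with probability at least $1/8$, a path from its outer vertical side to $\{0\}\times[0,s]$. A circuit in $\mathcal A_s$ links two such paths. By Claim 1 and Theorem \ref{thm:corr}(a), $p(t_i)\ge c$. So $\mathcal A_{t_i}$ contains a circuit with probability at least some $c_1>0$ that does not depend on $N$.

The annuli $\mathcal A_{t_i}$ with $i\in4\Z\cap[4,N-3]$ lie in $S_{t_N}\setminus S_s$ and are at mutual distance at least $2$. By Theorem \ref{thm:corr}(b), the probability that none of them contains a circuit is at most $(1-c_1)^{\lfloor(N-3)/4\rfloor/C}$. Fix $N=N(\kappa)$ so that this is less than $1/8$, and let $t=t_N$.

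A circuit in $(t,0)+(S_t\setminus S_s)$ around the inner square contains an arc in $S_t$ from $\{t\}\times[s,t]$ to $\{t\}\times[-t,-s]$. If such a circuit exists, then by $(*)$ the event $H_t([0,s])$ implies $H_t([s,t])$. This contradicts \eqref{e:narrow} with $a=s$. Hence $n\le C$.

\smallskip
For $R\ge2$, Claim 2 gives a good scale $s$ with $2s\le R\le Cs$, and the crossing estimate follows from Claim 1. Applied to $-f$, it shows that each $\mathcal A_{5^ir}$ contains a negative circuit with probability at least $c$. Theorem \ref{thm:corr}(b) now gives \eqref{e:arm}. \qed

\subsection{Proof of Proposition \ref{p:window}}
As in \cite{MV}, we apply the OSSS inequality to a truncated field. We integrate it over levels, using the threshold height of \cite{MRV}.

Write $v=q\star W$, where $W$ is planar white noise and $\hat q$ is a constant multiple of $\sqrt w$. Fix a smooth $\chi:\R^2\to[0,1]$ that equals $1$ on $\{|x|\le1/2\}$ and vanishes outside the unit disc. Set $q_r=q\chi(\cdot/r)$ and $v_r=q_r\star W$.

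\begin{lemma}\label{l:trunc}
If $v$ is $\kappa$-regular and satisfies \eqref{e:mod}, then for $2\le r\le R$,
\[
\|q-q_r\|_2\le Cr^{-1/4},\qquad \PP\Big(\sup_{S_{6R}}|v-v_r|>r^{-1/4}\log R\Big)\le C/R .
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:window} assuming Lemma \ref{l:trunc}]
Let $r=\sqrt R$ and $\varepsilon=R^{-1/10}$. Outside an event of probability $C/R$, we have $|v-v_r|\le\varepsilon$ on $S_{6R}$. Let $T$ be the supremum of the levels $\ell$ for which $\{v_r>\ell\}$ joins the top and bottom of our rectangle. By Proposition \ref{p:rsw} for $-v$, we have $\PP(T\le\varepsilon)\ge c$ for large $R$.

The variable $T$ is a function of the restrictions $W_i$ of $W$ to finitely many squares of the grid $r\Z^2$. Let $T^{(i)}$ be obtained by resampling $W_i$. The OSSS inequality \cite{OSSS} (see \cite{DRT} for general product spaces) states that
\begin{equation}\label{e:osss}
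\PP(T>\ell)\,\PP(T\le\ell)\le\sum_i\pi_i\,\PP\big(\id_{T>\ell}\ne\id_{T^{(i)}>\ell}\big)
\end{equation}
for any randomised algorithm that determines $\id_{T>\ell}$ and reveals $W_i$ with probability $\pi_i$.

For $\ell\ge\varepsilon$, choose a horizontal line through the rectangle uniformly at random. Explore, square by square, the components of $\{v_r>\ell\}$ in the rectangle that meet the line. To determine $v_r$ on a square, reveal the noise in it and in its eight neighbours. A square at distance $D\ge Cr$ from the line is revealed only if $\{v_r>\ell\}$ connects its $3r$-neighbourhood to the line. By \eqref{e:arm} this has probability at most $C(r/D)^c+C/R$. Averaging over the line gives $\pi_i\le CR^{-c}$. Integrating \eqref{e:osss} over $\ell\ge\varepsilon$, we obtain
\begin{equation}\label{e:int}
\E(T-\varepsilon)_+\le CR^{-c}\sum_i\E|T-T^{(i)}| .
\end{equation}

Shifting $W$ by $u\in L^2$ changes $T$ by at most $\|q_r\star u\|_\infty$. Hence $T$ is Lipschitz along $L^2$, and has a gradient $(D_iT)_i$ a.s.\ \cite[\S5.11]{Bog}. If $u$ has $L^2$-norm at most $1$ on each square, then $\|q_r\star u\|_\infty\le3\|q\|_2$. By duality, $\sum_i\|D_iT\|_2\le3\|q\|_2$. The Gaussian $L^1$ Poincar\'e inequality gives $\E|T-T^{(i)}|\le\sqrt{\pi/2}\,\E\|D_iT\|_2$, so the sum in \eqref{e:int} is bounded.

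By Markov's inequality, there is $\theta>0$ such that $T+\varepsilon<R^{-\theta}$ with probability tending to $1$. By planar duality, $\{v<R^{-\theta}\}$ then crosses the rectangle with probability tending to $1$. It remains to replace $v$ by $-v$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:trunc}]
By Plancherel's identity and \eqref{e:mod},
\[
\int q(x)^2|e^{ia\cdot x}-1|^2dx=C\big\|\sqrt{w(\cdot+a)}-\sqrt w\big\|_2^2\le C|a|^{1/2}.
\]
Averaging over $|a|\le1/r$ gives $\int_{|x|\ge r/2}q^2\le Cr^{-1/2}$, which is the first claim. So the stationary field $v-v_r$ has variance at most $Cr^{-1/2}$, while its gradient has variance at most $C$. By Dudley's bound, its expected supremum on a cell is at most $Cr^{-1/4}\sqrt{\log r}$. The second claim follows from the Borell--TIS inequality and a union bound over cells.
\end{proof}

\section{Percolation in higher dimensions}\label{s:high}

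In this section $F$ is an isotropic field on $\R^3$ satisfying $(\rho5)$, and $f,g,G$ are as in \eqref{e:fg}. We write \emph{w.h.p.} for `with probability tending to $1$ as $\delta\to0$'.

\subsection{Proof of Proposition \ref{p:gain}}
We need three lemmas.

\begin{lemma}\label{l:fg}
The fields $f$ and $g$ are independent. There is $\kappa$ such that $g$ and all the fields $f+\delta g$, $\delta\in[0,1]$, are $\kappa$-regular, isotropic, and satisfy \eqref{e:mod}.
\end{lemma}

Take $\theta=\theta(\kappa)$ from Proposition \ref{p:window}, and set
\[
K=2/\theta,\qquad R=\delta^{-K},\qquad J=\log R,\qquad r=\delta^{-1/10}.
\]
W.h.p.\ the values, gradients and Hessians of $f$ and $g$ have norm at most $J$ on $S_{6R}$. Define the set of \emph{nearly critical points}
\[
Z=\{x\in S_{5R}:|f(x)|\le3\delta J,\ |\nabla f(x)|\le7\sqrt\delta J\}.
\]
Link two cells $Q_i,Q_j$ that meet $Z$ if $|i-j|\le3r$, and call the resulting connected classes \emph{clusters}.

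\begin{lemma}\label{l:sparse}
W.h.p.\ every cluster has at most $C$ cells.
\end{lemma}

\begin{lemma}\label{l:couple}
There is a field $g'$, on an extension of the probability space, such that $(f,g')$ has the law of $(f,g)$ and w.h.p.\ $|g|\ge g'+c/J$ on $Z$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:gain} assuming Lemmas \ref{l:fg}--\ref{l:couple}]
Let $v=f+\delta g'$. By Proposition \ref{p:window}, w.h.p.\ there is a path $\gamma$ in $\{v>-\delta^2\}$ crossing $[-4R,4R]\times[-R/2,R/2]$. We may also assume that $g'$ obeys the same bounds on $S_{6R}$ as $f$ and $g$.

Move each $x\in\gamma$ to $y=x+\nabla v(x)/(2J)$. This map is continuous and $|y-x|\le1$, so the image of $\gamma$ crosses $[-3R,3R]\times[-R,R]$. The Hessian of $v$ has norm at most $2J$, so
\[
v(y)\ge v(x)+\frac{|\nabla v(x)|^2}{4J},\qquad|\nabla v(y)|\le2|\nabla v(x)| .
\]
If $v(y)\ge2\delta J$, then $G(y)\ge f(y)\ge\delta J$. Otherwise $-\delta^2<v(y)<2\delta J$ and $|\nabla v(x)|^2\le9\delta J^2$. Then $|f(y)|\le3\delta J$ and $|\nabla f(y)|\le7\sqrt\delta J$, that is, $y\in Z$. By Lemma \ref{l:couple},
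\[
G(y)\ge v(y)+c\delta/J\ge c\delta/J-\delta^2 .
\]
In both cases $G(y)>\delta^{3/2}$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:fg}]
Independence follows from the invariance of $\rho$ under reflection in the third coordinate. Write $\rho$ as a mixture of uniform measures on spheres, the radius $t>0$ having distribution $\nu$. The spectral densities of $f$ and $g$ are
\[
w_f(\xi)=\int_{t>|\xi|}\frac{(t^2-|\xi|^2)^{-1/2}}{2\pi t}\,d\nu(t),\qquad
w_g(\xi)=\int_{t>|\xi|}\frac{(t^2-|\xi|^2)^{1/2}}{2\pi t}\,d\nu(t).
\]
Both are bounded below near the origin, and by $(\rho5)$ both are at most $C(1+|\xi|)^{-8}$. The boundedness of $w_f$ near the origin also gives $\int t^{-2}d\nu<\infty$.

Translation by $a$ changes each of the functions $(1-|\xi|^2)^{\pm1/2}\id_{|\xi|<1}$ by at most $C|a|^{1/2}$ in $L^1$. By scaling, the left side of \eqref{e:mod} is at most $C|a|^{1/2}\int t^{-1/2}d\nu$ for $w_f$, and at most $C|a|^{1/2}\int t^{3/2}d\nu$ for $w_g$. Both integrals are finite. Finally, $f+\delta g$ has spectral density $w_f+\delta^2w_g$.
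\end{proof}

\begin{proof}[Proof of Lemma \ref{l:sparse}]
Fix an integer $k\ge4K$. The vector $(f,\nabla f)$ is non-degenerate at each point, and its covariances tend to zero at infinity by the Riemann--Lebesgue lemma. So there is $L$ such that its values at any $k$ points with mutual distances at least $L-2$ have a joint density bounded by $C$.

Suppose that some cluster has at least $k'=k\lceil2L+3\rceil^2$ cells. Take a connected subfamily of exactly $k'$ cells, and choose greedily from it $k$ points of $Z$ at mutual distances at least $L$. These distances are at most $Cr$. Move each point to the nearest point of $\sqrt\delta\,\Z^2$. Given the bound on the Hessian, the new points satisfy $|f|\le11\delta J$ and $|\nabla f|\le8\sqrt\delta J$.

For a given $k$-tuple of lattice points, this has probability at most $C(\delta^2J^3)^k$. The number of tuples is at most $CR^2\delta^{-1}(r^2/\delta)^{k-1}$. The union bound gives $CR^2(\delta r^2J^3)^k=C\delta^{4k/5-2K}J^{3k}$, which tends to zero.
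\end{proof}

\begin{proof}[Proof of Lemma \ref{l:couple}]
Write $g=q\star W$ with $W$ independent of $f$, and let $g_r=q_r\star W$. Condition on $f$, and hence on the clusters. If the conclusion of Lemma \ref{l:sparse} fails, put $g'=g$. Otherwise let $C_j$ be the union of the cells of the $j$th cluster, and let $U_j$ be its $r$-neighbourhood. The sets $U_j$ are disjoint.

Lemma \ref{l:maj}(ii), applied to $g$, gives $u_j\in L^2$ with $\|u_j\|_2\le C$ and $q\star u_j\ge1$ on $C_j$. By Lemma \ref{l:trunc}, $q_r\star u_j\ge1/2$ on $C_j$ for small $\delta$, and this is unchanged if $u_j$ is restricted to $U_j$. After normalising, we obtain a unit vector $e_j\in L^2(U_j)$ with $q_r\star e_j\ge c$ on $C_j$.

Let $\mathcal N$ be a standard normal variable. For $t>0$ define $\tau(t)$ by
\[
\PP(\mathcal N>\tau(t))=2\,\PP(\mathcal N>t),
\]
so that $\tau(|\mathcal N|)$ is standard normal. The integral of the normal hazard rate over $[\tau(t),t]$ equals $\log2$. That rate is increasing, and is at most $1+t$ at $t$. Hence
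\begin{equation}\label{e:tau}
t-\tau(t)\ge\frac{\log2}{1+t}.
\end{equation}

On $U_j$, decompose $W=\xi_je_j+W_j^\perp$, where $\xi_j=\langle W,e_j\rangle$, and let $\sigma_j$ be the sign of $\xi_j$. Define
\[
W'=\tau(|\xi_j|)\,e_j+\sigma_jW_j^\perp\quad\text{on }U_j,\qquad W'=W\quad\text{off }\textstyle\bigcup_jU_j .
\]
The variables $\sigma_j$, $|\xi_j|$ and $W_j^\perp$ are independent, and $W_j^\perp$ is symmetric. So, conditionally on $f$, $W'$ is a white noise. Set $g'=q\star W'$ and $g'_r=q_r\star W'$. Then $(f,g')$ has the law of $(f,g)$, and on $C_j$
\[
\sigma_jg_r-g'_r=\big(|\xi_j|-\tau(|\xi_j|)\big)\,q_r\star e_j .
\]
There are at most $CR^2$ clusters, so w.h.p.\ $|\xi_j|\le J$ for all $j$. By \eqref{e:tau} we then have $|g_r|\ge g'_r+c/J$ on $Z$. By Lemma \ref{l:trunc}, w.h.p.\ both $|g-g_r|$ and $|g'-g'_r|$ are at most $\delta^{1/40}J=o(1/J)$ on $Z$. The lemma follows.
\end{proof}

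\subsection{Proof of Theorem \ref{thm:perc}(b)}
Let $M(x)=\sup_{|z|\le1}|\partial_z^2F(x,z)|$, and let $R=\delta^{-K}$ as above. For $b\in\Z^2$ put $D_b=2Rb+S_{3R}$. Call $b$ \emph{open} if both of the following hold:
\begin{enumerate}[(I)]
\item $\{G>\delta^{3/2}\}$ crosses $2Rb+[-3R,3R]\times[-R,R]$ and $2Rb+[-R,R]\times[-3R,3R]$;
\item $M\le\delta^{-1/4}$ on $D_b$.
\end{enumerate}
Consider $n$ sites that are congruent modulo $4\Z^2$, so that their squares $D_b$ are at mutual distance at least $2R$. By Proposition \ref{p:gain} and Theorem \ref{thm:corr}(b), the probability that (I) fails at all of them is at most $\eta_1(\delta)^n$, where $\eta_1(\delta)\to0$.

For (II), let $h$ belong to the Cameron--Martin space of $F$, and let $\zeta$ be a test function on $\R^2$. For $z\in\R$ and a multi-index $|\beta|\le4$, axiom $(\rho5)$ gives
\[
\Big|\int\zeta(x)\,\partial^\beta h(x,z)\,dx\Big|^2\le\|h\|^2\int|\hat\zeta(\pi\lambda)|^2|\lambda|^{2|\beta|}\,d\rho(\lambda)\le C\|h\|^2\|\zeta\|_2^2 .
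\]
So $h$ has norm at most $C\|h\|$ in $W^{4,2}(\R^2\times[-1,1])$. By the Sobolev embedding,
\[
\sum_j\sup_{Q_j\times[-1,1]}|\partial_z^2h|^2\le C\|h\|^2 .
\]
Hence the sum $Y$ of $\sup_{D_b}M$ over our $n$ sites is $C\sqrt n$-Lipschitz along the Cameron--Martin space. Also $\E Y\le Cn\sqrt{\log R}$. By Gaussian concentration, for small $\delta$ the probability that (II) fails at all $n$ sites is at most $\PP(Y>n\delta^{-1/4})\le\exp(-cn\delta^{-1/2})$.

Among any $n$ closed sites, at least $n/32$ are congruent modulo $4\Z^2$ and fail the same condition. So $n$ given sites are all closed with probability at most $\eta(\delta)^n$, where $\eta(\delta)\to0$. By the Peierls argument, for small $\delta\le\varepsilon$ there is an infinite nearest-neighbour cluster of open sites with positive probability. The crossings in (I) at neighbouring open sites intersect. They therefore form an unbounded connected set $\Sigma\subset\R^2$ on which $G>\delta^{3/2}$ and $M\le\delta^{-1/4}$.

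Define the continuous function $\phi=\max(-\delta,\min(\delta,g))$. Then $\phi g=\min(g^2,\delta|g|)\ge\delta|g|-\delta^2$. By Taylor's formula, for $x\in\Sigma$ and small $\delta$,
\[
F(x,\phi(x))\ge f(x)+\phi(x)g(x)-\tfrac12\delta^2M(x)\ge G(x)-\delta^2-\tfrac12\delta^{7/4}>\tfrac12\delta^{3/2}=:u .
\]
The graph of $\phi$ over $\Sigma$ is thus an unbounded connected subset of $\{F>u\}$ in the slab. As $\pi_*\rho$ has no atoms, $F$ is ergodic under horizontal translations, so such a set exists almost surely. An unbounded nodal domain contains a rational point, so $\Pc>0$ by stationarity.

Finally let $|\ell|<u$. Almost surely $\ell$ is a regular value of $F$ on $\R^3$, and both $\{F>\ell\}$ and $\{F<\ell\}$ have unbounded components. A transversal path between two such components crosses some component of $\{F=\ell\}$ an odd number of times. That surface separates two unbounded connected sets, so it is unbounded. \qed

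\end{document}
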